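\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}{Claim}
\setlist{topsep=0.5ex,itemsep=0ex,parsep=0.25ex}
\newcommand{\J}{\mathcal{J}}

\title{A Linear-Time Algorithm for Packing Arborescences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1973, Edmonds proved that a digraph contains $k$ arc-disjoint spanning arborescences rooted at $r$ if and only if every vertex can be reached from $r$ by $k$ arc-disjoint paths.
For $k=2$, a depth-first search algorithm of Tarjan finds the arborescences in linear time. For $k\ge 3$, no linear-time algorithm was known.
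We give a deterministic algorithm which, in time $O(km)+k^{O(k)}n$, returns either $k$ such arborescences or a cut showing that they do not exist.
In particular, for every fixed $k$, the $k$-arc-connectivity of a digraph can be decided and certified in linear time.

The main ingredient is a way to perform linearly many splitting-off operations at once, all of them justified by a single laminar family of tight cuts.
\end{abstract}

\section{Introduction}

Connectivity problems are among the oldest applications of depth-first search.
Hopcroft and Tarjan \cite{HT73} used it to compute the triconnected components of a graph in linear time, and Aho, Hopcroft and Ullman \cite{AHU74} then asked for linear-time algorithms for every value $k$ of the connectivity.
For undirected graphs, Korhonen \cite{Kor25} recently gave such algorithms for $k$-edge-connected components and for $k$-vertex-connectivity, with running time $O(m)+k^{O(k^2)}n$.
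For digraphs, linear time has only been reached for the first few values of $k$. Bourneuf and Planken \cite{BP25} point to this gap, for vertex-connectivity, in their structural treatment of the Hopcroft--Tarjan theorem.

For arc-connectivity, the basic structural result is a theorem of Edmonds \cite{Edm73}.
An \emph{arborescence} of a digraph with root $r$ is a spanning tree whose arcs all point away from $r$.
Edmonds proved that there are $k$ arc-disjoint arborescences if and only if every nonempty vertex set avoiding $r$ is entered by at least $k$ arcs.
The arborescences give $k$ arc-disjoint paths from $r$ to every vertex in a single object of size $O(kn)$, whose validity is easy to check.

Finding them efficiently has been studied for fifty years.
Early polynomial algorithms are due to Tarjan \cite{Tar74}, Lov\'asz \cite{Lov76}, and Tong and Lawler \cite{TL83}.
Gabow \cite{Gab95} showed how to test Edmonds' condition in time $O(km\log(n^2/m))$, and how to build the arborescences in additional time $O(k^2n^2)$.
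Bhalgat, Hariharan, Kavitha and Panigrahi \cite{BHKP08} reached $\widetilde O(km+k^4n)$, and Zhou \cite{Zho26} matched this bound for the minimum-cost version.
Very recently, Fleischmann, Saranurak, Wang and Zhou \cite{FSWZ26}, building on \cite{FLSW26}, obtained a randomized $m^{1+o(1)}$-time algorithm for all $k$, and a deterministic $O(km\log n+kn\log^2 n)$-time algorithm.

Linear time was known for two arborescences, by an algorithm of Tarjan \cite{Tar76} implemented with the set-union structure of Gabow and Tarjan \cite{GT85}.
For the decision problem alone, it was also known for $k=3$, see Georgiadis, Italiano and Kosinas \cite{GIK24}.
We obtain linear time for every fixed $k$.

\begin{theorem}\label{thm:main}
There is a deterministic $\big(O(km)+k^{O(k)}n\big)$-time algorithm which, given an integer $k\geq 2$ and a digraph with $n$ vertices, $m$ arcs and a root $r$, returns either $k$ arc-disjoint arborescences, or a nonempty vertex set avoiding $r$ that is entered by fewer than $k$ arcs.
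\end{theorem}

A digraph is \emph{$k$-arc-connected} if every nonempty proper subset of its vertices is entered by at least $k$ arcs.

\begin{corollary}\label{cor:global}
There is a deterministic $\big(O(km)+k^{O(k)}n\big)$-time algorithm which decides whether a digraph is $k$-arc-connected.
If it is, the algorithm returns $k$ arc-disjoint out-arborescences and $k$ arc-disjoint in-arborescences with a common root. Their union is a $k$-arc-connected spanning subgraph with at most $2k(n-1)$ arcs.
Otherwise, it returns a nonempty proper vertex subset entered by fewer than $k$ arcs.
\end{corollary}

For fixed $k$, this is a directed counterpart of the linear-time sparse certificates of Nagamochi and Ibaraki \cite{NI92}.
Replacing each edge by two opposite arcs, it also gives a certifying linear-time test for the $k$-edge-connectivity of undirected graphs.

\paragraph{Overview of our algorithm.}

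To \emph{split off} two arcs $(a,v)$ and $(v,d)$ is to replace them by the arc $(a,d)$.
If we remove a vertex $v$ of in-degree $k$ by splitting off all its out-arcs, then arborescences of the smaller digraph can be extended to $v$ by a local change.
It therefore suffices to remove a constant fraction of the vertices in linear time, while preserving Edmonds' condition.
A vertex waiting to be removed is called a \emph{junction}.
We prove by induction on $\kappa$ that all the junctions can be removed, and $\kappa$ arborescences found, in linear time.

The difficulty is that splittings interact: many splittings can each be harmless and yet destroy the connectivity together.
We start from the solution for $\kappa-1$, which proposes a pair to split off at each junction.
If we followed all these proposals, every cut would still be entered by at least $\kappa-1$ arcs, and the cuts with exactly $\kappa-1$ would be subtrees of each of the $\kappa-1$ known arborescences.
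This lets us find, by one depth-first search, a set of proposals to withdraw, together with a laminar family of cuts showing why they were withdrawn.

If few proposals are withdrawn, we carry out the others.
If many are, we use their cuts in a positive way. By uncrossing, a cut which forbids one pair at a junction guarantees that a specific other pair is harmless.
Splitting off never increases the value of a cut, so these guarantees survive one another and can be used all at once.
This argument needs the cuts to have value exactly $\kappa$, which may fail in the actual digraph.
We run it in an auxiliary digraph, used only in the analysis, in which most junctions are partly disabled.

\paragraph{Comparison to earlier algorithms.}

Splitting off in digraphs goes back to Mader \cite{Mad82}, and its use for packing arborescences appears in \cite{BFJ95,BHKP08}; see also Cole and Hariharan \cite{CH03}.
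The uncrossing in Lemma~\ref{lem:flip} is a variant of the usual proof of such splitting theorems.
Shrinking the instance geometrically is the strategy of Bodlaender \cite{Bod96} and Korhonen \cite{Kor25}, who contract matchings in undirected graphs.
Proposition~\ref{prop:cover} implements a unit-cost case of Frank's two-phase algorithm for covering intersecting families \cite{Fra79,Fra99}. The implementation combines path-based depth-first search \cite{Gab00} with Gabow's idea of reading minimum cuts off a packing of trees \cite{Gab95,Gab16}.

The new parts are the simultaneous splitting of Proposition~\ref{prop:split} and the recursion built on it.
The algorithm uses no augmenting paths, dynamic trees or set-union structures, and its proof does not rely on Edmonds' theorem.
The price is an exponential dependence on $k$, so the algorithms of \cite{FSWZ26} remain faster when $k$ is large.

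\paragraph{Open problems and related work.}

Our results concern arc-connectivity, and we do not settle the vertex version raised in \cite{BP25}.
For fixed $k$, the $k$-vertex-connectivity of a digraph can be tested in randomized near-linear time \cite{FNSYY20}.
We also do not compute the $k$-edge-connected components of a general digraph. This can be done in linear time for $k\le3$ \cite{GIK24}, and we refer to \cite{GKKPP26} for larger $k$.
Both problems lead to auxiliary vertices with more out-arcs than in-arcs, which cannot in general be removed by splitting off.
Finally, it would be interesting to know whether Theorem~\ref{thm:main} holds with a polynomial dependence on $k$.

\paragraph{Organization of the paper.}

Section~\ref{sec:prelim} introduces networks with junctions.
Section~\ref{sec:cover} studies tight cuts and shows how to cover them.
In Section~\ref{sec:split}, we use these covers to split off many pairs at once.
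We assemble the algorithm and prove Theorem~\ref{thm:main} in Section~\ref{sec:build}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Cuts and arborescences}

Digraphs may have loops and parallel arcs, and they come with a root $r$.
Let $D$ be a digraph on $V$ and let $X\subseteq V$.
An arc $(u,v)$ has \emph{tail} $u$ and \emph{head} $v$.
It \emph{enters} $X$ if $u\notin X$ and $v\in X$. It is \emph{inside} $X$ if $u,v\in X$, and \emph{outside} $X$ if $u,v\notin X$.
We write $\rho_D(X)$ for the number of arcs of $D$ entering $X$, and similarly $\rho_E(X)$ for a set $E$ of arcs.

A \emph{cut} is a nonempty subset of $V\setminus\{r\}$.
We call $D$ \emph{$\kappa$-rooted} if $\rho_D(X)\ge\kappa$ for every cut $X$.
A \emph{$j$-packing} is a family of $j$ arc-disjoint arborescences. We allow $j=0$.
Every arborescence enters every cut, so a digraph with a $j$-packing is $j$-rooted.

The function $\rho_D$ is \emph{submodular}, that is, $\rho_D(X)+\rho_D(Y)\ge\rho_D(X\cap Y)+\rho_D(X\cup Y)$.
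We will use the following standard facts.

\begin{observation}\label{obs:basic}
\begin{enumerate}[(i)]
\item If $h$ is submodular and at least $j$ on every cut, and $X,Y$ are intersecting cuts with $h(X)=h(Y)=j$, then $h(X\cap Y)=h(X\cup Y)=j$.
\item If $M$ is a digraph on a superset of $V$, then $X\mapsto\min\{\rho_M(Y): Y\cap V=X\}$ is submodular on $V$.
\item Replacing two arcs $(u,z)$ and $(z,v)$ by $(u,v)$ does not increase the number of arcs entering any set.
\end{enumerate}
\end{observation}

\subsection{Networks and junctions}

From now on, $k\ge2$ is a given integer.
A \emph{junction} $J$ on $V$ consists of two lists of vertices of $V$, its \emph{tails} and its \emph{heads}. The lists have the same length $|J|$, with $1\le|J|\le k$, and may contain repetitions.
A \emph{network} $N=(V,E,\J)$ is a digraph $(V,E)$ with a family $\J$ of junctions on $V$.
For $X\subseteq V$, we set
\[
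f_J(X)=\min\big(\#\{\text{heads of $J$ in }X\},\ \#\{\text{tails of $J$ not in }X\}\big),
\qquad
f_N(X)=\rho_E(X)+\sum_{J\in\J}f_J(X),
\]
counting with multiplicity.
One should picture $J$ as an extra vertex, with arcs from its tails and to its heads, which is put in $X$ or out of $X$ according to which is cheaper.
In particular, $f_J$ is submodular.
The network is \emph{$\kappa$-rooted} if $f_N(X)\ge\kappa$ for every cut $X\subseteq V\setminus\{r\}$.

To \emph{split off} a pair $(a,d)$ from $J$, where $a$ is a tail and $d$ is a head, we remove one occurrence of each from its list and add the arc $(a,d)$ to $E$. A junction which becomes empty is deleted.
A \emph{pairing} of $J$ is a bijection between its two lists. It defines $|J|$ arcs from tails to heads, the \emph{strands} of $J$.
Given a pairing of every junction, the digraph $D$ formed by $E$ and all the strands is a \emph{resolution} of $N$.
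If $\rho_J(X)$, $\mathrm{in}_J(X)$ and $\mathrm{out}_J(X)$ count the strands of $J$ that enter $X$, are inside $X$ and are outside $X$, then
\begin{equation}\label{eq:junction}
f_J(X)=\rho_J(X)+\min\big(\mathrm{in}_J(X),\mathrm{out}_J(X)\big).
\end{equation}
Hence $f_N\ge\rho_D$.
A \emph{$j$-solution} of $N$ is a resolution, given with its pairings, together with a $j$-packing of it.

Finally, we measure networks by
\[
s(N)=\sum_{J\in\J}|J|,\qquad \Phi(N)=(k+1)(|V|-1)+s(N),\qquad \|N\|=\Phi(N)+|E|+1 .
\]

\section{Covering tight cuts}\label{sec:cover}

In this section, $D$ is a digraph on $n$ vertices with a $j$-packing $A_1,\dots,A_j$.
The arcs of $D$ that belong to no $A_i$ are \emph{free}, and a cut $X$ is \emph{tight} if $\rho_D(X)=j$.

\subsection{The structure of tight cuts}

Fix a preorder numbering of each $A_i$.
The \emph{$i$-first} vertex of a set is its first vertex in the numbering of $A_i$.

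\begin{lemma}\label{lem:tight}
A cut $X$ is tight if and only if no free arc enters $X$ and, for every $i$, each vertex of $X$ other than the $i$-first one has its $A_i$-parent in $X$.
In particular, a tight cut induces a subtree of every $A_i$.
\end{lemma}

\begin{proof}
The arc of $A_i$ whose head is the $i$-first vertex of $X$ enters $X$.
This gives $j$ entering arcs, and the condition says that there are no others.
\end{proof}

The goal of this section is the following result.

\begin{proposition}\label{prop:cover}
There is an $O((j+1)n+|E(D)|+|O|)$-time algorithm which, given $D$, a $j$-packing of $D$ and a set $O$ of further arcs on the same vertices, either returns a tight cut entered by no arc of $O$, or returns a set $F\subseteq O$ for which there are tight cuts $(Z_e)_{e\in F}$ with the following properties.
\begin{enumerate}[(C1)]
\item Every tight cut is entered by an arc of $F$.
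\item For every $e\in F$, the arc $e$ is the unique arc of $F$ entering $Z_e$.
\item Any two of the cuts $Z_e$ are nested or disjoint, and every arc of $O$ enters at most one of them.
\end{enumerate}
In the second case, the algorithm also reports, for every arc of $O$, which cut $Z_e$ it enters, if any.
\end{proposition}

We call the cuts $Z_e$ \emph{witnesses}.
Note that the arcs of $F$ have distinct heads.
Indeed, if $e\ne e'$ had the same head, then their witnesses would be nested, say $Z_e\subseteq Z_{e'}$, and $e'$ would enter $Z_e$.

\subsection{The search}

We first select arcs greedily, always covering a minimal uncovered tight cut.

\begin{lemma}\label{lem:search}
In the time of Proposition~\ref{prop:cover}, we can either find a tight cut entered by no arc of $O$, or compute arcs $e_1,\dots,e_q\in O$ and tight cuts $Y_1,\dots,Y_q$, some of which are declared to be witnesses, such that the following holds.
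\begin{enumerate}[(S1)]
\item Every tight cut is entered by some $e_t$.
\item The arc $e_t$ enters $Y_t$, and none of $e_1,\dots,e_{t-1}$ does. Every tight cut which meets $Y_t$ and is entered by none of $e_1,\dots,e_{t-1}$ contains $Y_t$.
\item Every arc of $O$ enters at most one witness, and every $e_t$ enters one.
\end{enumerate}
The cuts $Y_t$ are returned as a forest of inclusions, and the witness entered by each arc of $O$ is reported.
\end{lemma}

By (S2), if $s<t$ then $Y_s\subsetneq Y_t$ or $Y_s\cap Y_t=\emptyset$, so this forest is well defined.

\begin{proof}
At any time, call a tight cut \emph{open} if no arc selected so far enters it.
Each vertex is \emph{new}, \emph{done}, or belongs to one of the disjoint \emph{groups} $B_1,\dots,B_p$ kept on a stack, with $B_p$ on top.
Initially, $r$ is done and all other vertices are new.
A group stores its $i$-first vertex for each $i$, a list of \emph{pending} vertices, and two lists of arcs of $O$ whose heads lie in the group, the \emph{sleeping} arcs and the \emph{awake} arcs.
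We use two operations.
\begin{itemize}
\item To \emph{push} a new vertex $v$, we put the group $\{v\}$ on the stack. Its pending vertices are the tails of the free arcs with head $v$. All arcs of $O$ with head $v$ are sleeping.
\item To \emph{merge} two groups, we take their union and concatenate their lists. For each $i$, we compare their two $i$-first vertices, and add the $A_i$-parent of the later one to the pending list.
\end{itemize}
Whenever the stack is empty, we push a new vertex, or stop if there is none.
Otherwise, we do one of the following.
\begin{enumerate}[(1)]
\item If $B_p$ has a pending vertex $u$, we remove it from the list.
If $u$ is new, we push it.
If $u\in B_h$, we merge $B_h,\dots,B_p$ into one group.
If $u$ is done, we declare all vertices on the stack done and empty the stack.
\item If $B_p$ has no pending vertex, we scan its awake arcs, discarding those with tail in $B_p$, until we find one that enters $B_p$.
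If there is none, we declare $B_p$ a witness and scan all its sleeping arcs: we discard those with tail in $B_p$ and wake the others. If no arc is woken, we return $B_p$.
We now have an awake arc entering $B_p$. We remove it from its list, select it as the next arc $e_t$, set $Y_t=B_p$, and add the tail of $e_t$ to the pending list of $B_p$.
\end{enumerate}

\begin{claim}\label{cl:inv}
The following invariants hold.
\begin{enumerate}[(I1)]
\item No open cut contains a done vertex.
\item An open cut which meets $B_h$ contains $B_h\cup\dots\cup B_p$ and all pending vertices of these groups.
\item Let $u$ be the tail of a free or selected arc with head in $B_h$, or the $A_i$-parent of a vertex of $B_h$ other than the $i$-first one. Then $u$ is pending for $B_h$ or lies in $B_h\cup\dots\cup B_p$.
\end{enumerate}
\end{claim}

\begin{proof}
Every vertex added to the pending list of a group belongs to every open cut containing that group.
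This follows from Lemma~\ref{lem:tight} for pushes and merges, and from the definition of open cuts for selections.
Moreover, the family of open cuts only shrinks.

Consider step (1). By (I2), every open cut meeting a group of the stack contains $u$.
If $u$ is new, then (I2) is preserved by pushing it.
If $u\in B_h$, then an open cut meeting one of $B_h,\dots,B_p$ meets $B_h$, and so contains them all. Thus (I2) is preserved by the merges.
If $u$ is done, then no open cut meets the stack, so (I1) is preserved.

For (I3), each vertex $u$ is added to the pending list as soon as the invariant starts to apply to it. When it leaves the list, either the stack is emptied or $u$ ends up in the top group.
\end{proof}

In step (2), the group $B_p$ is an open cut by (I3) and Lemma~\ref{lem:tight}. Together with (I2), this gives (S2).
When the search stops, every vertex is done, so (S1) follows from (I1).

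Now let $o\in O$ enter a group $B_p$ at the time it is declared a witness.
Then $o$ has not been selected, since $B_p$ is open.
It has not been discarded, since a discarded arc has both ends in one group.
It is not awake, since no awake arc enters $B_p$.
So $o$ is sleeping, and it is woken at this step.
Hence the arcs entering a witness are exactly those woken there.
Each arc is woken at most once and selected arcs have been woken, which proves (S3).
This also shows that if we return $B_p$, then no arc of $O$ enters it.

It remains to bound the running time.
Number the vertices in the order in which they are pushed.
The groups on the stack are consecutive intervals of this numbering, and we store the first number of each.
We can then test membership in $B_p$ in constant time. When $u\in B_h$, we merge the two top groups until $u$ lies in the top group.
There are fewer than $n$ merges, each taking time $O(j+1)$.
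At most $|E(D)|+jn+|O|$ vertices are ever added to pending lists, and each arc of $O$ is woken, selected and discarded at most once.
To build the forest, each group also keeps a list of its maximal subsets among the singletons and the cuts $Y_s$ found so far. When $Y_t$ is created, it becomes the parent of the members of this list and replaces them.
\end{proof}

\subsection{Pruning the selected arcs}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
Apply Lemma~\ref{lem:search}, and suppose that it returns $e_1,\dots,e_q$.
For $t=q,\dots,1$, we \emph{keep} $e_t$ unless an arc already kept has its head in $Y_t$.
Let $F$ be the set of kept arcs.

If $u>t$ and the head of $e_u$ lies in $Y_t$, then $Y_t\subseteq Y_u$, so $e_u$ enters $Y_t$.
Hence some kept arc enters $Y_t$.
Suppose that two kept arcs $e_u$ and $e_w$ do, with $u<w$. Then $t\le u$ by (S2), and the head of $e_w$ lies in $Y_t\subseteq Y_u$, so $e_u$ would not have been kept.
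Thus exactly one arc of $F$ enters each $Y_t$.

For $e\in F$, let $Z_e$ be the witness entered by $e$. Then (C2) and (C3) hold, and every witness is some $Z_e$.
To compute $F$, whenever we keep $e_t$ we mark all the cuts on the path of the forest from the head of $e_t$ up to $Y_t$. Each cut is marked exactly once, so this takes time $O(n+q)$.

For (C1), let $F_t=F\cup\{e_1,\dots,e_t\}$.
We show by downward induction that $F_t$ enters every tight cut. For $t=q$, this is (S1).
Assume it for $t$, and suppose that no arc of $F_{t-1}$ enters the tight cut $X$.
Then $e_t\notin F$, and $e_t$ is the only arc of $F_t$ entering $X$.
In particular $X$ meets $Y_t$, so $Y_t\subseteq X$ by (S2).
Let $e_u$ be the kept arc entering $Y_t$. Then $u>t$ and $Y_t\subseteq Y_u$, and $e_u$ is the only arc of $F_t$ entering $Y_u$.

The cut $X\cup Y_u$ is tight by Observation~\ref{obs:basic}(i), and an arc entering it must enter $X$ or $Y_u$.
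The arc $e_t$ has its head in $Y_u$ and does not enter $Y_u$, so its tail is in $Y_u$.
The arc $e_u$ has its head in $X$ and does not enter $X$, so its tail is in $X$.
Hence no arc of $F_t$ enters $X\cup Y_u$, a contradiction.
\end{proof}

\section{Splitting off many pairs at once}\label{sec:split}

Throughout this section, $0\le j<k$. Our main result is the following.

\begin{proposition}\label{prop:split}
There is an $O(k\|N\|)$-time algorithm which, given a $(j+1)$-rooted network $N=(V,E,\J)$ and a $j$-solution of $N$, splits off one pair from each of at least $|\J|/5$ junctions, so that the resulting network is $(j+1)$-rooted.
\end{proposition}

\subsection{Representing junctions by arcs}

By \eqref{eq:junction}, a junction adds to the value of a cut exactly when one of its strands is inside the cut and another is outside.
For tight cuts, this condition can be expressed by a single arc.

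\begin{lemma}\label{lem:links}
There is an $O(k\|N\|)$-time algorithm which, given a network $N$ and a $j$-solution with resolution $D$, computes
\begin{itemize}
\item a digraph $D^+$ on $V\cup\{x_P: P\text{ a strand}\}$, with a $j$-packing, and
\item for every ordered pair $(P,Q)$ of distinct strands of the same junction, an arc $\ell(P,Q)$ on these vertices, which is not part of $D^+$,
\end{itemize}
such that the following holds, where $X^+=X\cup\{x_P: P\text{ is inside }X\}$.
\begin{enumerate}[(i)]
\item The tight cuts of $D^+$ are exactly the sets $X^+$ for $X$ a tight cut of $D$.
\item If $X$ is tight in $D$, then $\ell(P,Q)$ enters $X^+$ if and only if $P$ is outside $X$ and $Q$ is inside $X$.
\end{enumerate}
\end{lemma}

We call the arcs $\ell(P,Q)$ \emph{links}.

\begin{proof}
Let $A_1,\dots,A_j$ be the packing.
Subdivide each strand $P=(a,c)$ by the vertex $x_P$.
Attach $x_P$ as a leaf to every $A_i$ that does not contain $P$, each time by a new arc $(a,x_P)$.
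Finally, add two free arcs $(a,x_P)$ and $(c,x_P)$.

Let $Y$ be a tight cut of $D^+$ and let $X=Y\cap V$.
No free arc enters $Y$, so $x_P\in Y$ only if $P$ is inside $X$. In particular $X$ is a cut.
For every set $Y$ with this property,
\[
\rho_{D^+}(Y)=\rho_D(X)+\#\{P: P\text{ is inside }X\text{ and }x_P\notin Y\}.
\]
Since $\rho_D(X)\ge j$, this proves (i).

Let $P=(a,c)$ and let $w$ be the head of $Q$.
Set $u=c$ if $P$ belongs to some $A_i$ and $w$ is a descendant of $c$ in $A_i$ (possibly $w=c$), and set $u=a$ otherwise.
This can be decided in constant time from preorder numbers and subtree sizes.
We define $\ell(P,Q)=(u,x_Q)$.

For (ii), it suffices to show that if a tight cut $X$ contains $w$ and an end of $P$, then it contains $u$.
If $P$ is free, then $c\in X$ implies $a\in X$.
If $P\in A_i$, then $u$ lies on the path of the tree $A_i$ between $w$ and either end of $P$, and $X$ contains this path by Lemma~\ref{lem:tight}.
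There are at most $k\,s(N)$ links, which gives the running time.
\end{proof}

As a first application, we can discard all but a few arcs of a network.

\begin{lemma}\label{lem:sparse}
There is an $O(k\|N\|)$-time algorithm which, given a $(j+1)$-rooted network $N=(V,E,\J)$ and a $j$-solution, returns $E'\subseteq E$ such that $(V,E',\J)$ is $(j+1)$-rooted.
The set $E'$ contains every arc of $E$ used by the packing and contains no loop. Every vertex is the head of at most $j+1$ arcs of $E'$, and $r$ is the head of none.
\end{lemma}

\begin{proof}
Let $E_0$ be the set of arcs of $E$ used by the packing, and let $N_0=(V,E_0,\J)$.
The given solution is a $j$-solution of $N_0$, so $f_{N_0}\ge j$ on cuts.
Apply Lemma~\ref{lem:links} to $N_0$ and add all links to $D^+$ as free arcs.
By \eqref{eq:junction}, the tight cuts are now the sets $X^+$ for $X$ a cut with $f_{N_0}(X)=j$.
Since $N$ is $(j+1)$-rooted, each of them is entered by an arc of $O=E\setminus E_0$.
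Proposition~\ref{prop:cover} thus returns a set $F$, and we take $E'=E_0\cup F$.
The arcs of $F$ have distinct heads and each of them enters a cut, which gives the remaining properties.
\end{proof}

\subsection{Choosing the pairs}\label{subsec:choose}

We now describe the algorithm of Proposition~\ref{prop:split}. Let $D$ be the given resolution.
In each junction $J$, choose one strand $S_J=(a_J,c_J)$ and call it \emph{special}. The other strands are \emph{ordinary}.
Let
\[
f^-_J(X)=\rho_J(X)+\min\big(\#\{\text{ordinary strands of $J$ inside }X\},\ \#\{\text{ordinary strands of $J$ outside }X\}\big).
\]
By \eqref{eq:junction}, this is what $J$ contributes after $S_J$ is split off. In particular, $f^-_J$ is submodular.
Set $f^-=\rho_E+\sum_J f^-_J$. We have $f^-\ge\rho_D\ge j$ on cuts.

A cut $X$ is \emph{critical} if $f^-(X)=j$.
Equivalently, $X$ is tight in $D$, and no junction has an ordinary strand inside $X$ and another one outside $X$.
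We say that a critical cut $X$ has
\begin{itemize}
\item \emph{type 1 at $J$} if $S_J$ is inside $X$ and some ordinary strand of $J$ is outside $X$;
\item \emph{type 2 at $J$} if $S_J$ is outside $X$ and some ordinary strand of $J$ is inside $X$.
\end{itemize}
In the first case no ordinary strand of $J$ is inside $X$, and in the second case none is outside $X$.
By \eqref{eq:junction}, a critical cut $X$ satisfies
\begin{equation}\label{eq:type}
f_J^-(X)=\rho_J(X),\qquad
f_J(X)=\begin{cases}\rho_J(X)+1&\text{if $X$ has a type at $J$,}\\ \rho_J(X)&\text{otherwise.}\end{cases}
\end{equation}

For an ordinary strand $P$ of $J$, we call $\ell(P,S_J)$ a \emph{type-1 link} of $J$ and $\ell(S_J,P)$ a \emph{type-2 link} of $J$.
Build $D^+$ by Lemma~\ref{lem:links}, and add to it, as free arcs, all links between two ordinary strands.
Its tight cuts are now the sets $X^+$ with $X$ critical, and we identify $X^+$ with $X$.
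A critical cut has type $\tau$ at $J$ if and only if it is entered by a type-$\tau$ link of $J$.

Since $N$ is $(j+1)$-rooted, \eqref{eq:type} shows that every critical cut has a type at some junction.
So Proposition~\ref{prop:cover}, applied to the set $O$ of all type-1 and type-2 links, returns a set $F$ with witnesses $(Z_e)_{e\in F}$.

\begin{lemma}\label{lem:unique}
For every junction $J$ and every $\tau\in\{1,2\}$, at most one witness has type $\tau$ at $J$.
In particular, $F$ contains at most one type-$\tau$ link of $J$.
\end{lemma}

\begin{proof}
Let $Z$ and $Z'$ be witnesses of type $\tau$ at $J$.
If $\tau=1$, then $S_J$ is inside both. If $\tau=2$, then some ordinary strand is inside $Z$, and it is not outside $Z'$.
In both cases they intersect, so we may assume that $Z\subseteq Z'$ by (C3).

If $\tau=1$, take an ordinary strand $P$ outside $Z'$. Then $\ell(P,S_J)$ enters both cuts.
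If $\tau=2$, take an ordinary strand $P$ inside $Z$. Then $\ell(S_J,P)$ enters both cuts.
Hence $Z=Z'$ by (C3). The last statement follows from (C2).
\end{proof}

A junction is \emph{active} if one of its links is in $F$.
Two distinct active junctions \emph{conflict} if the witness of a link of one of them has a type at the other.
By Lemma~\ref{lem:unique}, any $t$ active junctions span at most $2t$ conflicts.
The conflict graph is therefore $4$-degenerate, and we can $5$-colour it in linear time.
Let $W$ be a largest colour class.

For $J\in W$, let $e_J$ be the type-2 link of $J$ in $F$ if there is one, and its type-1 link in $F$ otherwise.
Let $P_J=(b_J,d_J)$ be the ordinary strand involved in $e_J$, and let $Z_J=Z_{e_J}$.
Thus one of $S_J$ and $P_J$ is inside $Z_J$ and the other is outside $Z_J$.
The algorithm ends as follows.
\begin{itemize}
\item From every inactive junction $J$, split off $(a_J,c_J)$.
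\item From every junction $J\in W$, split off $(a_J,d_J)$.
\end{itemize}
At least $|\J|/5$ pairs are split off.
The conflicts can be read from the output of Proposition~\ref{prop:cover}, so the running time is $O(k\|N\|)$.
It remains to prove that the resulting network is $(j+1)$-rooted.

\subsection{An auxiliary digraph}

We now define a digraph $M$ which is still well connected, and in which the cuts $Z_J$ have no slack.
For each junction $J$, we build a digraph $M_J$ on $V$ and two new vertices $y_J,z_J$. Every strand of $J$ is replaced by a \emph{route} with its own arcs.
\begin{itemize}
\item The special strand is routed as $a_J\to z_J\to c_J$.
\item Every ordinary strand $(b,d)$ is routed as $b\to y_J\to d$, with one exception: if $J\in W$, then $P_J$ is routed as $b_J\to y_J\to z_J\to d_J$.
\item If $J\notin W$, we add an \emph{extra} arc $(y_J,z_J)$ if $F$ contains a type-1 link of $J$, and an extra arc $(z_J,y_J)$ if $F$ contains a type-2 link of $J$.
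\end{itemize}
Let $M$ be the union of $(V,E)$ and all the $M_J$. For $X\subseteq V$, let
\[
g_J(X)=\min\{\rho_{M_J}(Y):Y\cap V=X\},\qquad g(X)=\rho_E(X)+\sum_{J\in\J} g_J(X).
\]
Then $g(X)=\min\{\rho_M(Y):Y\cap V=X\}$, and all these functions are submodular.

\begin{lemma}\label{lem:gadget}
Let $J$ be a junction and let $X$ be a critical cut.
\begin{enumerate}[(i)]
\item We have $f^-_J\le g_J\le f_J$ on all subsets of $V$. If $J$ is inactive, then $g_J=f_J^-$.
\item If $X$ has no type at $J$, then $g_J(X)=\rho_J(X)$.
\item If $J\notin W$ and $X$ has type $\tau$ at $J$, then $g_J(X)>\rho_J(X)$ if and only if $F$ contains a type-$\tau$ link of $J$.
\item If $J\in W$, and one of $S_J,P_J$ is inside $X$ and the other is outside $X$, then $g_J(X)>\rho_J(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Putting $y_J$ and $z_J$ on the same side gives $g_J\le f_J$.
Deleting the extra arcs and shortcutting the routes at $z_J$ gives $g_J\ge f^-_J$, by Observation~\ref{obs:basic}(iii).
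If $J$ is inactive, equality is reached by putting $z_J$ on the side of $a_J$. This proves (i), and (ii) follows from \eqref{eq:type}.

Now let $Y\cap V=X$.
The route of each strand entering $X$ contains an arc entering $Y$.
So does the route of a strand inside $X$ if it has a vertex not in $Y$, and the route of a strand outside $X$ if it has a vertex in $Y$.
This gives (iv), because the routes of $S_J$ and $P_J$ share $z_J$.

For (iii), suppose that $\tau=1$.
By the previous paragraph, $\rho_{M_J}(Y)=\rho_J(X)$ is only possible if $z_J\in Y$ and $y_J\notin Y$.
For this choice, the routes contribute exactly $\rho_J(X)$, since no ordinary strand is inside $X$.
The only extra arc that can enter $Y$ is $(y_J,z_J)$, and it does if it is present.
If $\tau=2$, the only possible choice is $y_J\in Y$ and $z_J\notin Y$.
The routes again contribute exactly $\rho_J(X)$, since no ordinary strand is outside $X$, and the only extra arc that can enter $Y$ is $(z_J,y_J)$.
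\end{proof}

\begin{lemma}\label{lem:noslack}
If $J\in W$, then $g_{K}(Z_J)=\rho_{K}(Z_J)$ for every junction $K\ne J$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:gadget}(ii), we may assume that $Z_J$ has some type $\tau$ at $K$.
Then $K\notin W$, since $W$ contains no conflict.
If $F$ contained a type-$\tau$ link $e$ of $K$, then $Z_e=Z_J$ by Lemma~\ref{lem:unique}, and so $e=e_J$ by (C2), which is impossible.
We conclude by Lemma~\ref{lem:gadget}(iii).
\end{proof}

\begin{lemma}\label{lem:Mconn}
Every cut $X$ satisfies $g(X)\ge j+1$.
\end{lemma}

\begin{proof}
Suppose not, and let $X$ be an inclusion-wise minimal cut with $g(X)\le j$.
Since $g\ge f^-\ge j$, the cut $X$ is critical and $g_K(X)=\rho_K(X)$ for every junction $K$.
By (C1), some link $e\in F$ enters $X$. Let $J$ be its junction.
By Lemma~\ref{lem:gadget}(iii) and (iv), we have $J\in W$ and $e\ne e_J$.
Hence $e$ has type 1 and $e_J$ has type 2.
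So $X$ has type 1 at $J$, while $P_J$ is inside $Z_J$ and $S_J$ is outside $Z_J$.
By Lemma~\ref{lem:gadget}(iv), the strand $P_J$ is not outside $X$. Thus $X\cap Z_J\neq\emptyset$.

Consider the submodular function $g^*=f_J^-+\rho_E+\sum_{K\ne J}g_K$, which satisfies $f^-\le g^*\le g$.
We have $g^*(X)=j$, and $g^*(Z_J)=j$ by Lemma~\ref{lem:noslack}.
By Observation~\ref{obs:basic}(i), the cut $X'=X\cap Z_J$ satisfies $g^*(X')=j$, so it is critical.
The strand $S_J$ is not inside $X'$, and no ordinary strand of $J$ is inside $X$, so $X'$ has no type at $J$.
By Lemma~\ref{lem:gadget}(ii), we get $g(X')=g^*(X')=j$.
As $a_J\in X\setminus X'$, this contradicts the minimality of $X$.
\end{proof}

\subsection{Flipping the junctions}

For $J\in W$, the vertex $z_J$ has two in-arcs, from $a_J$ and $y_J$, and two out-arcs, to $c_J$ and $d_J$.
To \emph{flip} $J$ is to delete $z_J$ and add the arcs $(a_J,d_J)$ and $(y_J,c_J)$.
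Call a vertex set $Y$ \emph{proper} if $Y\cap V$ is a cut.

\begin{lemma}\label{lem:flip}
After all the junctions of $W$ are flipped in $M$, every proper set is entered by at least $j+1$ arcs.
\end{lemma}

\begin{proof}
The property holds in $M$ by Lemma~\ref{lem:Mconn}.
We flip the junctions one at a time and show that it is preserved.
Let $J$ be the next junction, and drop the index $J$ from $a,b,c,d,y,z$.
For a set $Y$ avoiding $z$, let $\sigma(Y)$ count the arcs of the current digraph that enter $Y$ and are not incident with $z$. Note that $\sigma$ is submodular.

\begin{claim}\label{cl:Z}
There is a set $Z$ avoiding $z$ such that $Z\cap V=Z_J$, $\sigma(Z)\le j$, and $y\in Z$ if and only if $e_J$ has type 2.
\end{claim}

\begin{proof}
We first construct $Z$ in $M$, before any flip.
For each $K\ne J$, place $y_K$ and $z_K$ so as to attain $g_K(Z_J)$, which equals $\rho_K(Z_J)$ by Lemma~\ref{lem:noslack}. Place $y$ as prescribed.

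If $e_J$ has type 1, then $y\notin Z$, and no ordinary strand of $J$ is inside $Z_J$.
If $e_J$ has type 2, then $y\in Z$, and no ordinary strand of $J$ is outside $Z_J$.
Neither $S_J$ nor $P_J$ enters $Z_J$.
So in both cases, exactly $\rho_J(Z_J)$ arcs of $M_J$ not incident with $z$ enter $Z$.
The total is $\rho_D(Z_J)=j$.
By Observation~\ref{obs:basic}(iii), flipping other junctions and removing their deleted vertices from $Z$ does not increase this count.
\end{proof}

For $Y$ avoiding $z$, let $\varphi(Y)$ be the minimum of the number of $c,d$ that are in $Y$ and the number of $a,y$ that are not in $Y$, counted with multiplicity.
Considering the two possible sides for $z$, we see that
\begin{equation}\label{eq:before}
\sigma(Y)+\varphi(Y)\ge j+1\qquad\text{for every proper set $Y$ avoiding $z$.}
\end{equation}
Call a proper set \emph{bad} if it is entered by at most $j$ arcs after the flip, and suppose that $Y$ is bad.
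Apply \eqref{eq:junction} to the tails $a,y$ and the heads $c,d$, paired as the two new arcs.
It shows that $\varphi(Y)$ exceeds the number of new arcs entering $Y$ only if one new arc is inside $Y$ and the other is outside.
By \eqref{eq:before}, this must be the case.
Hence, among the four neighbours $a,y,c,d$ of $z$,
\begin{equation}\label{eq:bad}
\text{every bad set contains exactly $a,d$ or exactly $y,c$.}
\end{equation}
Moreover, $\sigma(Y)\le j$.
On the other hand, $Z$ contains exactly $a,c$ if $e_J$ has type 1, and exactly $y,d$ if it has type 2.
So $Y$ and $Z$ share exactly one of the four neighbours.

Suppose first that $Y\cap Z\cap V\ne\emptyset$, so that $Y\cap Z$ and $Y\cup Z$ are proper.
If the shared neighbour is $a$ or $y$, then $\varphi(Y\cap Z)=0$ and $\varphi(Y\cup Z)=1$.
If it is $c$ or $d$, then $\varphi(Y\cap Z)=1$ and $\varphi(Y\cup Z)=0$.
By \eqref{eq:before} and submodularity,
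\[
2j+2\le\sigma(Y\cap Z)+\sigma(Y\cup Z)+1\le\sigma(Y)+\sigma(Z)+1\le 2j+1,
\]
a contradiction.

Therefore $Y\cap Z_J=\emptyset$, and the shared neighbour is $y$.
So $e_J$ has type 2, and $y,c\in Y$.
After the flip, the arcs at $y$ form the route $b\to y\to c$ and the routes of the ordinary strands other than $P_J$.
Each of these routes has an end in $Z_J$, because $b\in Z_J$ and no ordinary strand is outside $Z_J$.
Hence none of them has both ends in $Y$.
It follows that removing $y$ from $Y$ does not increase the number of entering arcs on any of these routes.
So $Y\setminus\{y\}$ is bad as well. It contains $c$ but not $y$, which contradicts \eqref{eq:bad}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
Let $N'$ be the network returned in Section~\ref{subsec:choose}, and let $M'$ be obtained from $M$ by flipping every junction of $W$.
We compare the contribution of each junction $J$ to $f_{N'}(X)$ with its contribution to $\min\{\rho_{M'}(Y):Y\cap V=X\}$.

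If $J\in W$, the flipped digraph $M_J$ consists of the arc $(a_J,d_J)$ and of the vertex $y_J$, joined to the remaining tails and heads of $J$. The two contributions are then equal.
If $J$ is inactive, they are equal by Lemma~\ref{lem:gadget}(i).
In the remaining case, $J$ is unchanged in $N'$ and $f_J\ge g_J$.
By Lemma~\ref{lem:flip}, we get $f_{N'}(X)\ge j+1$ for every cut $X$.
\end{proof}

\section{Building the arborescences}\label{sec:build}

\subsection{Turning vertices into junctions}

Proposition~\ref{prop:split} makes progress when there are many junctions.
When there are few, we create new ones.

\begin{lemma}\label{lem:demote}
Let $1\le\kappa\le k$, and let $N=(V,E,\J)$ be a $\kappa$-rooted network with $n'=|V|-1\ge1$ and $s(N)\le \frac{n'}{4(k+1)}$.
Suppose that $E$ has no loop, that every vertex is the head of at most $\kappa$ arcs of $E$, and that $r$ is the head of none.
In time $O(k\|N\|)$, we can compute a $\kappa$-rooted network $N'$ with at most $|E|$ arcs such that
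\[
\Phi(N')\le\Phi(N)-\frac{n'}{2(k+1)(2k+1)} .
\]
Every $\kappa$-solution of $N'$ can be turned into a $\kappa$-solution of $N$ in time $O(k\|N\|)$.
\end{lemma}

\begin{proof}
Since $|E|\le\kappa n'$, at least $n'/(\kappa+1)\geq n'/(k+1)$ non-root vertices are the tail of at most $\kappa$ arcs of $E$.
At most $2s(N)$ vertices appear in junctions.
So at least $n'/(2(k+1))$ non-root vertices have out-degree at most $\kappa$ and appear in no junction.
Each of them has in-degree exactly $\kappa$, because $N$ is $\kappa$-rooted.
Among them, we greedily choose a set $I$ of at least $n'/(2(k+1)(2k+1))$ pairwise non-adjacent vertices.

We replace each $v\in I$ and its arcs by a junction $J_v$ of size $\kappa$.
Its tails are the tails of the in-arcs of $v$. Its heads are the heads of the out-arcs of $v$, padded with copies of $r$.
Call the resulting network $N'$.
For every cut $X$ of $N'$, we have $f_{N'}(X)=\min_{I'\subseteq I}f_N(X\cup I')\ge\kappa$.
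Each vertex of $I$ decreases $\Phi$ by $k+1-\kappa\ge1$.

Now let $A_1,\dots,A_\kappa$ be the packing in a $\kappa$-solution of $N'$. We keep the pairings of the junctions in $\J$.
Fix $v\in I$.
Each strand of $J_v$ corresponds to an in-arc of $v$. If it is used by the packing, then its head is not $r$, so it also corresponds to an out-arc of $v$.

For every $i$ such that $A_i$ uses strands of $J_v$, choose one whose tail has minimum depth in $A_i$, and assign the corresponding in-arc of $v$ to $i$.
These in-arcs are distinct, as the $A_i$ are arc-disjoint.
Assign the remaining in-arcs of $v$ bijectively to the remaining indices.
In each $A_i$, replace every strand of $J_v$ by the corresponding out-arc of $v$, and add the in-arc assigned to $i$.
Doing this for all $v\in I$ gives arc-disjoint subgraphs $A'_1,\dots,A'_\kappa$ of a resolution of $N$, in which every non-root vertex has exactly one in-arc.

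Label each vertex of $V\setminus I$ by its depth in $A_i$, and each $v\in I$ by the label of its parent in $A_i'$ plus $1/2$.
By the choice of the in-arcs, labels increase strictly along every arc of $A'_i$.
So $A_i'$ has no directed cycle, and it is an arborescence.
\end{proof}

\subsection{The recursion}

\begin{theorem}\label{thm:network}
There is a $k^{O(k)}\|N\|$-time algorithm which, given an integer $0\le\kappa\le k$ and a $\kappa$-rooted network $N$, returns a $\kappa$-solution of $N$.
\end{theorem}

\begin{proof}
We define a procedure $\textsc{Pack}(\kappa,N)$.
If $\kappa=0$ or $V=\{r\}$, it pairs the junctions arbitrarily and there is nothing else to do.
Otherwise, let $n'=|V|-1$ and proceed as follows.
\begin{enumerate}[(1)]
\item Compute a $(\kappa-1)$-solution of $N$ by calling $\textsc{Pack}(\kappa-1,N)$.
\item Apply Lemma~\ref{lem:sparse} with $j=\kappa-1$ to get a $\kappa$-rooted network $N_1$. The solution from step (1) is still a $(\kappa-1)$-solution of $N_1$.
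\item If $s(N)>\frac{n'}{4(k+1)}$, apply Proposition~\ref{prop:split} to $N_1$. Otherwise, apply Lemma~\ref{lem:demote} to $N_1$. Let $N_2$ be the resulting $\kappa$-rooted network.
\item Call $\textsc{Pack}(\kappa,N_2)$, and turn its output into a $\kappa$-solution of $N$.
\end{enumerate}
Step (4) is possible in both cases.
In the first case, every resolution of $N_2$ is a resolution of $N_1$. In the second case, we use Lemma~\ref{lem:demote}.
A $\kappa$-solution of $N_1$ gives one of $N$, since $N$ only has more arcs.

\begin{claim}\label{cl:shrink}
Let $\delta=1/(25(k+1)^3)$. Then $\Phi(N_2)\le(1-\delta)\Phi(N)$ and $\|N_2\|\le 3\Phi(N)$.
\end{claim}

\begin{proof}
In the first case of step (3), we have $\Phi(N)\le5(k+1)^2s(N)$, and $\Phi$ decreases by at least $|\J|/5\ge s(N)/(5k)$.
In the second case, $\Phi(N)\le(k+2)n'$, and $\Phi$ decreases by at least $n'/(2(k+1)(2k+1))$.
Both decreases are at least $\delta\Phi(N)$.
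Finally, $N_2$ has at most $\kappa n'+|\J|\le\Phi(N)$ arcs, and $\Phi(N)\ge1$.
\end{proof}

Unfolding the calls in step (4) gives a sequence of networks starting with $N$.
By Claim~\ref{cl:shrink}, this sequence is finite and its total size is at most $(1+3/\delta)\|N\|=O(k^3)\|N\|$.
On each of these networks $N'$, we make one call with parameter $\kappa-1$ and spend $O(k\|N'\|)$ further time.
By induction on $\kappa$, the procedure is correct and runs in time $t_\kappa\|N\|$, where $t_0=O(1)$ and $t_\kappa=O(k^3)\cdot(t_{\kappa-1}+k)$.
Hence $t_\kappa=k^{O(k)}$ for all $\kappa\le k$.
\end{proof}

We can now prove our main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G$ be the input digraph. We compute a $\kappa$-packing of $G$ for $\kappa=1,\dots,k$ in turn.
Given a $(\kappa-1)$-packing, let $D$ be the spanning subgraph formed by its arcs, and let $O$ be the set of all other arcs of $G$.
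Apply Proposition~\ref{prop:cover} with $j=\kappa-1$, in time $O(kn+m)$.

If it returns a cut $X$, then $\rho_G(X)=\kappa-1<k$, and we output $X$.
Otherwise, $D+F$ is $\kappa$-rooted by (C1). It has at most $\kappa(n-1)$ arcs, since the arcs of $F$ have distinct heads.
Viewing $D+F$ as a network without junctions, Theorem~\ref{thm:network} gives a $\kappa$-packing in time $k^{O(k)}n$.
The $k$ rounds take time $O(km)+k^{O(k)}n$ in total.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:global}]
We may assume that $k\ge2$, the case $k=1$ being solved by two graph searches.
Choose any root $r$, and apply Theorem~\ref{thm:main} to the digraph and to its reverse.
If the first call returns a set $X$, we output $X$. If the second call returns a set $X$, we output its complement.

Otherwise, we have $k$ arc-disjoint out-arborescences and $k$ arc-disjoint in-arborescences rooted at $r$.
A nonempty proper vertex subset is entered by each out-arborescence if it avoids $r$, and by each in-arborescence if it contains $r$.
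Their union is therefore $k$-arc-connected.
\end{proof}

\end{document}
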